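\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Sharp Hessian Integrability for Singular Monge--Amp\`ere Solutions]{Inner Variation and Sharp Hessian Integrability for Singular Solutions of the Monge--Amp\`ere Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal interior Hessian integrability of Aleksandrov solutions of $\lambda\le\det D^2u\le\Lambda$ in $\R^n$ when strict convexity is not assumed. We prove that $D^2u\in L\log^2L$ locally, with an a priori estimate. For $n\ge3$, no faster-growing Orlicz function is admissible, even when $\det D^2u=1$. This closes the gap between Mooney's $L\log^\e L$ estimate for small $\e$ and his counterexample to $L\log^ML$ for large $M$. We also show that the singular set has Hausdorff measure zero for the gauge $r^{n-1}|\log r|^2$, and that the exponent $2$ is again optimal. The main tool is a Hardy-type inequality for the tangent-plane gap, obtained from an inner variation along Le's supporting-point displacement field.
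\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

This paper studies the second derivatives of convex solutions of the Monge--Amp\`ere equation near the points where strict convexity fails. Let $0<\lambda\le\Lambda$. We consider bounded convex functions $u$ that satisfy
\begin{equation}\label{MA}
 \lambda\le\det D^2u\le\Lambda\qquad\text{in }B_1\subset\R^n
\end{equation}
in the sense of Aleksandrov, that is, $\lambda|E|\le|\p u(E)|\le\Lambda|E|$ for all Borel sets $E\subset B_1$. No boundary condition is imposed. We say that $u$ is strictly convex at $x$ if some supporting affine function at $x$ agrees with $u$ only at $x$. The remaining points form the \emph{singular set} $\Sigma$.

\medskip
Away from $\Sigma$, the regularity theory is classical. Caffarelli \cite{C1,C3} proved that strictly convex solutions of \eqref{MA} are $C^{1,\alpha}$, and that they are $W^{2,p}$ for every finite $p$ if the right-hand side is continuous \cite{C2}. Under \eqref{MA} alone, De Philippis--Figalli \cite{DF} showed that their Hessians belong to $L\log^kL$ for every $k$. De Philippis--Figalli--Savin \cite{DFS} and Schmidt \cite{Sch} improved this to $L^{1+\e}$. All these estimates depend on a modulus of strict convexity. In the plane such a modulus is automatic; see Lu--Yan--Yu--Zhou \cite{LYYZ} for recent work on sharp planar Hessian integrability.

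\medskip
For $n\ge3$, the examples of Pogorelov \cite{P} and Caffarelli \cite{C4} show that $\Sigma$ can be nonempty even when $\det D^2u=1$. Mooney \cite{M1} proved that $\mathcal H^{n-1}(\Sigma)=0$ and deduced that every solution of \eqref{MA} is in $W^{2,1}_{\rm loc}$. He also showed that no exponent $1+\e$ works for all solutions. The correct integrability is therefore logarithmic. In \cite{M2}, Mooney obtained the estimate
\[
 \int_{B_{1/2}}\Delta u\,\log^\e(1+\Delta u)\,dx\le C\qquad\text{for some small }\e>0,
\]
through a logarithmic refinement of his bound on $\Sigma$. In the same paper he constructed a solution whose Hessian is not in $L\log^ML$ for large $M$. To our knowledge, these have remained the best results in both directions. For further singular solutions and their role in optimal transport, see Rakshit--Sen \cite{RS} and McCann--Rakshit \cite{MR}.

\medskip
The problem left open by \cite{M2} is to find the true power of the logarithm. We show that it equals $2$ in every dimension $n\ge3$, for all $\lambda$ and $\Lambda$, and that it is attained.

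\subsection{The main results}
We begin with the a priori estimate.

\begin{thm}[Interior $L\log^2L$ estimate]\label{thm:main}
Let $n\ge2$ and let $u$ be a bounded convex solution of \eqref{MA}. Then $u\in W^{2,1}_{\rm loc}(B_1)$, and
\begin{equation}\label{eq:main}
 \int_{B_{1/2}}\|D^2u\|\log^2\big(2+\|D^2u\|\big)\,dx\le C,
\end{equation}
where $C$ depends only on $n,\lambda,\Lambda$ and an upper bound for $\osc_{B_1}u$.
\end{thm}

The same argument controls the size of the singular set. For $\eta\ge0$, let $\mathcal H^{n-1,\eta}$ be the Hausdorff measure with gauge $r^{n-1}|\log r|^\eta$.

\begin{thm}[Size of the singular set]\label{thm:sing}
Under the assumptions of Theorem~\ref{thm:main}, and with $C$ as there,
\[
 \mathcal H^{n-1,2}(\Sigma)=0\qquad\text{and}\qquad\int_{B_{1/2}}\frac{dx}{\dist(x,\Sigma)}\le C.
\]
\end{thm}

Neither exponent $2$ can be increased. In fact, \eqref{eq:main} admits no improvement at all in the Orlicz scale.

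\begin{thm}[Sharpness]\label{thm:sharp}
Let $n\ge3$.
\begin{enumerate}
\item[(i)] Let $\omega:[0,\infty)\to[0,\infty)$ be a Borel function with $\omega(t)/\log^2t\to\infty$ as $t\to\infty$. Then there is a bounded convex solution of $\det D^2u=1$ in $B_1$ such that
\[
 \int_{B_{1/2}}\|D^2u\|\,\omega\big(\|D^2u\|\big)\,dx=\infty.
\]
\item[(ii)] For every $\eta>2$, there is a bounded convex solution of $\det D^2u=1$ in $B_1$ such that $\mathcal H^{n-1,\eta}(\Sigma\cap B_{1/2})=\infty$.
\end{enumerate}
\end{thm}

\subsection{Ideas of the proofs}
Our starting point is a device of Le \cite[Sections 3.2--3.4]{Le}, introduced to study degenerate equations with zero boundary values. He measures the gap $e(x)$ between the tangent plane of $u$ at $x$ and the graph of $u$ over a fixed level set. He then makes an inner variation along the field $Y(x)=x-z(x)$, where $z(x)$ is the point at which the gap is attained. Since $z$ is the gradient of a convex function evaluated at $Du$, one has
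\begin{equation}\label{eq:Le}
 De=(D^2u)Y,\qquad DY=I-B\,D^2u\quad\text{with }B\ge0.
\end{equation}
The sign of $B$ gives divergence inequalities, which in \cite{Le} lead to the decay of the Hessian mass in a boundary collar.

\medskip
We replace the level set by a fixed sphere. The gap then becomes the maximal height of a section centered at $x$, which is the quantity used by Mooney \cite{M2}, and it vanishes exactly on $\Sigma$. Thus the sets $\{e<h\}$ are collars of the singular set. The new step is to test the inequality $\dive Y\le n$ against the singular weight $1/e$. Because $|Y|$ is bounded below, this yields a Hardy-type inequality of the form
\[
 \int\frac1e+\int(D^2u)^{-1}D\log e\cdot D\log e\le C\int\tr\big((D^2u)^{-1}\big).
\]
The lower bound on the determinant controls the right-hand side. A second integration by parts then bounds $\int|\log e|^2\Delta u$. The estimate of \cite{DFS} is needed only in a crude form, to pass from $\log(1/e)$ to $\log\|D^2u\|$.

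\medskip
For the examples we follow the scheme of \cite{M1,M2}: a subsolution that is singular along one line is translated and placed under suitable boundary data. What is new is a family of subsolutions that reaches the critical exponent.

\medskip\noindent
{\bf Notation.}
\begin{enumerate}
\item[$\bullet$] $B_r(x)$ is an open ball, $B_r=B_r(0)$, and $|E|$ is the Lebesgue measure of $E$.
\item[$\bullet$] $\|A\|$ is the Hilbert--Schmidt norm, so that $\|A\|\le\tr A$ when $A\ge0$.
\item[$\bullet$] $P(E;U)$ is the perimeter of $E$ in an open set $U$.
\item[$\bullet$] The letter $e$ always denotes the gap; the exponential function is written $\exp$.
\item[$\bullet$] In Sections \ref{sec:prelim} and \ref{sec:decay}, $C$ denotes a constant depending only on $n,\lambda,\Lambda$ and the Lipschitz bound $L$ in \eqref{eq:norm}.
\end{enumerate}

\medskip
Section~\ref{sec:prelim} introduces the gap and explains heuristically where the exponent $2$ comes from. Theorems~\ref{thm:main} and \ref{thm:sing} are proved in Section~\ref{sec:decay}, and Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}.

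\section{Normalization and the tangent-plane gap}\label{sec:prelim}

For $x_0\in B_{1/2}$, the function $100\,u(x_0+x/10)$ solves the same equation in $B_5$. Strict convexity at a point is a local property, since contact sets are convex. By a covering argument, it therefore suffices to assume that
\begin{equation}\label{eq:norm}
 \lambda\le\det D^2u\le\Lambda\quad\text{in }B_5,\qquad u\text{ is $L$-Lipschitz in }B_{9/2},\qquad L\ge1,
\end{equation}
and to prove the conclusions of Theorems~\ref{thm:main} and \ref{thm:sing} in $B_1$. By convexity, $L$ is controlled by the oscillation of $u$.

\subsection{Known interior estimates}
We use the following results of Caffarelli \cite{C1,C3} and De Philippis--Figalli--Savin \cite[Theorem 1.1]{DFS}. See \cite{F} for these and for the basic theory of Aleksandrov solutions.

\begin{thm}\label{thm:known}
Let $S$ be a bounded convex domain. Let $w\in C(\overline S)$ be convex, with $w=0$ on $\p S$ and $\lambda\le\det D^2w\le\Lambda$ in $S$.
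\begin{enumerate}
\item[(i)] The function $w$ is strictly convex and of class $C^1$ in $S$.
\item[(ii)] There are $\e\in(0,1)$ and $C$, depending only on $n,\lambda,\Lambda$, with the following property. If $B_1\subset S\subset B_n$, then $\|w\|_{W^{2,1+\e}(S')}\le C$, where $S'=\{w<\frac12\min w\}$.
\end{enumerate}
\end{thm}

We also need to regularize $u$. For $0<\delta<1/2$, let $u_\delta$ be a standard mollification of $u$ at scale $\delta$. The absolutely continuous part of the Monge--Amp\`ere measure has as its density the determinant of the pointwise Hessian. Hence this determinant is at least $\lambda$ almost everywhere. The distributional Hessian dominates the pointwise one, and $\det^{1/n}$ is concave and monotone on nonnegative matrices. It follows that
\begin{equation}\label{eq:moll}
 u_\delta\in C^\infty(\overline{B_4})\text{ is convex},\qquad\det D^2u_\delta\ge\lambda,\qquad|Du_\delta|\le L\quad\text{in }\overline{B_4}.
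\end{equation}

\subsection{The gap and the singular set}

\begin{defn}[Tangent-plane gap]
For $x\in B_4$ and $q\in\p u(x)$, let
\[
 e(x,q)=\min_{|z|=4}\big\{u(z)-u(x)-q\cdot(z-x)\big\}\in[0,16L].
\]
For $h>0$, let $S_h(x,q)=\{z\in B_4:u(z)<u(x)+q\cdot(z-x)+h\}$.
\end{defn}

\begin{lem}\label{lem:gap}
Assume \eqref{eq:norm}.
\begin{enumerate}
\item[(i)] The number $e(x)=e(x,q)$ does not depend on $q\in\p u(x)$, and it vanishes if and only if $x\in\Sigma$.
\item[(ii)] If $0<h<e(x)$, then $u$ is differentiable at $x$, and $S_h(x)=S_h(x,Du(x))$ satisfies
\[
 B_{h/(2L)}(x)\subset S_h(x)\Subset B_4,\qquad S_h(x)\cap\Sigma=\emptyset.
\]
Consequently,
\begin{equation}\label{eq:edist}
 e(x)\le2L|x-x_0|\qquad\text{for all }x\in B_4\text{ and }x_0\in\Sigma\cap B_4.
\end{equation}
\item[(iii)] The gaps $e_\delta$ of $u_\delta$ converge to $e$ locally uniformly in $B_4$ as $\delta\to0$. In particular, $e$ is continuous.
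\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $0<h<e(x,q)$. Then $S_h(x,q)\Subset B_4$. By Theorem~\ref{thm:known}(i), $u$ is strictly convex and $C^1$ in this section. Thus $\p u(x)=\{q\}$, and the section does not meet $\Sigma$. If instead $e(x,q)=0$ for every $q\in\p u(x)$, then every supporting plane at $x$ touches the graph over $\p B_4$, so $x\in\Sigma$. This proves (i).

The remaining assertions of (ii) follow from the bound $u(z)-u(x)-q\cdot(z-x)\le2L|z-x|$.

For (iii), let $\delta_k\to0$ and $x_k\to x\in B_4$. Along a subsequence, $Du_{\delta_k}(x_k)$ converges to some $q\in\p u(x)$. Since $u_\delta\to u$ uniformly on $\overline{B_4}$, we get $e_{\delta_k}(x_k)\to e(x,q)=e(x)$. The limit does not depend on the subsequence, which proves (iii).
\end{proof}

We measure closeness to the singular set by
\begin{equation}\label{eq:psi}
 \psi=1+\log\frac{16L}{e}\ge1,\qquad\text{with }\psi=+\infty\text{ on }\Sigma.
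\end{equation}

\subsection{Heuristics for the exponent}
This subsection is only motivation and is not used later. Follow a line that crosses the layers $\{e\approx2^{-j}\}$ for $j=1,\dots,J$. Suppose that the slope of $u$ along the line increases by $\gamma_j$ in the $j$-th layer. The Lipschitz bound forces $\sum\gamma_j\le C$. On the other hand, we expect the $j$-th layer to have thickness about $2^{-j}/\gamma_j$. The line then contributes
\[
 \sum_{j\le J}\frac1{\gamma_j}\ge\frac{J^2}{\sum_{j\le J}\gamma_j}\ge cJ^2
\]
to the integral of $1/e$. If $1/e$ is integrable, the lines that reach depth $J$ have measure $O(J^{-2})$. Each of them carries a bounded Hessian mass. This suggests that the mass of $\{e<2^{-J}\}$ decays like $J^{-2}$, and that the worst case is the one where the $\gamma_j$ are all equal. The example for Theorem~\ref{thm:sharp}(i) is built on this pattern.

\section{Higher integrability and decay of the Hessian mass near the singular set}\label{sec:decay}

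The core of the paper is the following estimate. Here $\Delta u$ is understood as a nonnegative measure.

\begin{prop}[Weighted Hessian mass]\label{prop:mass}
Assume \eqref{eq:norm}. Then
\begin{equation}\label{eq:mass}
 \int_{B_2}\frac{dx}{e}+\int_{B_2}\psi^2\,d(\Delta u)+\int_1^\infty\tau\,P\big(\{\psi>\tau\};B_2\big)\,d\tau\le C.
\end{equation}
In particular, $|\Sigma\cap B_2|=0$ and $\Delta u(\Sigma\cap B_2)=0$.
\end{prop}

We first prove the corresponding bounds for smooth functions. In Sections \ref{sec:hardy} and \ref{sec:caccio}, we assume only that
\begin{equation}\label{eq:smooth}
 u\in C^\infty(\overline{B_4})\text{ is convex},\qquad\det D^2u\ge\lambda,\qquad|Du|\le L.
\end{equation}
We write $A=D^2u$. We also fix $\chi\in C_c^\infty(B_3)$ with $0\le\chi\le1$, $\chi=1$ on $B_2$, and $|D\chi|\le2$.

\subsection{The inner variation and a Hardy-type inequality}\label{sec:hardy}
Define the convex, $4$-Lipschitz function
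\[
 \phi(q)=\max_{|z|=4}\{q\cdot z-u(z)\}.
\]
Then
\[
 e(x)=x\cdot Du(x)-u(x)-\phi(Du(x)).
\]
Under \eqref{eq:smooth}, $e$ is Lipschitz and positive on $\overline{B_3}$. At each point where $\phi$ is differentiable, $D\phi(q)$ is the maximizing point, so $|D\phi(q)|=4$. Since $Du$ is a diffeomorphism onto its image, the displacement field
\[
 Y(x)=x-D\phi(Du(x))
\]
is defined almost everywhere. It satisfies
\begin{equation}\label{eq:Y}
 De=AY,\qquad1\le|Y|\le7\qquad\text{a.e. in }B_3.
\end{equation}
As $D\psi=-AY/e$, the energy density of $\psi$ for the linearized operator is
\[
 G:=A^{-1}D\psi\cdot D\psi=\frac{AY\cdot Y}{e^2}.
\]

\begin{lem}[Hardy-type inequality]\label{lem:hardy}
Assume \eqref{eq:smooth}. Then
\[
 \int\frac\chi e\,dx+\int\chi^2G\,dx\le C(n)\int_{B_3}\tr(A^{-1})\,dx\le C(n,\lambda,L).
\]
\end{lem}

\begin{proof}
\emph{Step 1: the inner variation.} We claim that
\begin{equation}\label{eq:inner}
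 \int\chi^2G\,dx\le(n+28)\int\frac\chi e\,dx.
\end{equation}
Let $\tilde\phi$ be a mollification of $\phi$. It is smooth and convex, with $|D\tilde\phi|\le4$. Define $\tilde e$ and $\tilde Y$ as above, with $\tilde\phi$ in place of $\phi$. If the mollification parameter is small, then $\tilde e>0$ on $\overline{B_3}$. With $B=D^2\tilde\phi(Du)\ge0$, differentiation gives the identities \eqref{eq:Le}:
\[
 D\tilde e=A\tilde Y,\qquad D\tilde Y=I-BA.
\]
The product of two nonnegative symmetric matrices has nonnegative trace. Hence
\[
 \dive\tilde Y=n-\tr(BA)\le n.
\]
Integrating by parts and using $|\tilde Y|\le7$, we find
\[
 \int\chi^2\frac{A\tilde Y\cdot\tilde Y}{\tilde e^2}
 =-\int\chi^2\,\tilde Y\cdot D\Big(\frac1{\tilde e}\Big)
 =\int\frac{\chi^2\dive\tilde Y+2\chi D\chi\cdot\tilde Y}{\tilde e}
 \le(n+28)\int\frac\chi{\tilde e}.
\]
As the mollification is removed, $\tilde e\to e$ uniformly and $\tilde Y\to Y$ boundedly almost everywhere. This proves \eqref{eq:inner}.

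\medskip\noindent
\emph{Step 2: absorption.} The least eigenvalue of $A$ is at least $1/\tr(A^{-1})$. Therefore \eqref{eq:Y} gives
\[
 1\le|Y|^2\le(AY\cdot Y)\tr(A^{-1}),\qquad\text{that is,}\qquad\frac1e\le G^{1/2}\big(\tr A^{-1}\big)^{1/2}.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:inner},
\[
 \Big(\int\frac\chi e\Big)^2\le\int\chi^2G\int_{B_3}\tr(A^{-1})\le(n+28)\int\frac\chi e\int_{B_3}\tr(A^{-1}).
\]
The integral of $\chi/e$ is finite, so we may divide by it. Together with \eqref{eq:inner}, this proves the first inequality of the lemma.

\medskip\noindent
\emph{Step 3: the lower bound on the determinant.} The product $\det A\,\tr(A^{-1})$ is the $(n-1)$-st elementary symmetric function of the eigenvalues of $A$. It is therefore at most $\det(I+A)$. The map $x\mapsto x+Du(x)$ is injective and sends $B_3$ into $B_{3+L}$. Consequently,
\[
 \lambda\int_{B_3}\tr(A^{-1})\,dx\le\int_{B_3}\det(I+A)\,dx\le|B_{3+L}|.
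\]
This is the second inequality.
\end{proof}

\subsection{The Caccioppoli-type estimate}\label{sec:caccio}
The energy bound for $\psi$ now controls the Hessian mass with the weight $\psi^2$.

\begin{lem}\label{lem:caccio}
Assume \eqref{eq:smooth}. Then
\[
 \int\chi^2\psi^2\Delta u\,dx+\int\chi^2|D(\psi^2)|\,dx\le C(n,\lambda,L).
\]
\end{lem}

\begin{proof}
The largest eigenvalue of $A$ is at most $\Delta u$, so
\begin{equation}\label{eq:Dpsi}
 |D\psi|^2\le G\,\Delta u.
\end{equation}
Let $m=\int\chi^2\psi^2\Delta u\,dx$, which is finite. Integration by parts and \eqref{eq:Dpsi} give
\begin{align*}
 m&=-2\int\chi^2\psi\,D\psi\cdot Du\,dx-2\int\chi\psi^2\,D\chi\cdot Du\,dx\\
 &\le2L\,m^{1/2}\Big(\int\chi^2G\,dx\Big)^{1/2}+4L\int\chi\psi^2\,dx.
\end{align*}
By \eqref{eq:psi}, we have $\psi^2\le C(L)/e$. Hence Lemma~\ref{lem:hardy} bounds both integrals in the last line. We obtain $m\le C(m^{1/2}+1)$, and so $m\le C$. Using \eqref{eq:Dpsi} once more,
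\[
 \int\chi^2|D(\psi^2)|\,dx\le2m^{1/2}\Big(\int\chi^2G\,dx\Big)^{1/2}\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mass}]
By \eqref{eq:moll}, Lemmas \ref{lem:hardy} and \ref{lem:caccio} apply to $u_\delta$ with constants independent of $\delta$. Lemma~\ref{lem:gap}(iii) and Fatou's lemma bound the first term in \eqref{eq:mass}.

Let $\psi_\delta$ be defined by \eqref{eq:psi} from $e_\delta$, and fix $T>1$. The continuous functions $\min\{\psi_\delta,T\}$ converge to $\min\{\psi,T\}$ uniformly on $\overline{B_3}$. The measures $\Delta u_\delta\,dx$ converge weakly to $\Delta u$. It follows that
\[
 \int\chi^2\min\{\psi,T\}^2\,d(\Delta u)\le C.
\]
By lower semicontinuity, the total variation of $\min\{\psi,T\}^2$ in $B_2$ is also at most $C$. The coarea formula for functions of bounded variation \cite[Chapter 5]{EG} turns this into
\[
 \int_1^T2\tau\,P\big(\{\psi>\tau\};B_2\big)\,d\tau\le C.
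\]
Letting $T\to\infty$ proves \eqref{eq:mass}. The last assertion holds because $e=0$ and $\psi=\infty$ on $\Sigma$.
\end{proof}

\subsection{Higher integrability of the Hessian}
We return to a solution of \eqref{eq:norm}, and write $\bar e=e/(16L)\le1$. The next lemma records that the estimate of \cite{DFS} degenerates at most polynomially in the gap. The value of the power is irrelevant.

\begin{lem}\label{lem:crude}
Assume \eqref{eq:norm}, and let $\e$ be as in Theorem~\ref{thm:known}. Then $u\in W^{2,1+\e}_{\rm loc}(B_4\setminus\Sigma)$, and
\[
 \int_{B_1\setminus\Sigma}\bar e^{\,n+5}\|D^2u\|^{1+\e}\,dx\le C.
\]
\end{lem}

\begin{proof}
Let $x\in B_4\setminus\Sigma$ and $h=e(x)/2$, and let $\ell$ be the tangent affine function at $x$. By John's lemma, there is an affine map $T$ with $B_1\subset T(S_h(x))\subset B_n$. By Lemma~\ref{lem:gap}(ii), its linear part $T_0$ satisfies
\[
 \|T_0\|\le C/h,\qquad|\det T_0|\ge4^{-n}.
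\]
The function $w=|\det T_0|^{2/n}(u-\ell-h)\circ T^{-1}$ satisfies the hypotheses of Theorem~\ref{thm:known}(ii), with $S'=T(S_{h/2}(x))$. Since
\[
 D^2u=|\det T_0|^{-2/n}\,T_0^T(D^2w\circ T)\,T_0,
\]
we get $u\in W^{2,1+\e}(S_{h/2}(x))$ and
\[
 \int_{S_{h/2}(x)}\|D^2u\|^{1+\e}\le Ch^{-2-2\e}\le Ch^{-4}.
\]

For $j\ge1$, let $D_j=\{x\in B_1:2^{-j}<\bar e(x)\le2^{1-j}\}$. If $x\in D_j$, then $S_{h/2}(x)$ contains $B_{2^{-j}}(x)$. At most $C2^{jn}$ such balls, with centers in $D_j$, are needed to cover $D_j$. Thus
\[
 \int_{D_j}\|D^2u\|^{1+\e}\le C2^{j(n+4)}.
\]
Multiplying by $2^{(1-j)(n+5)}$ and summing over $j$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume \eqref{eq:norm}. The distributional Hessian of $u$ is a matrix-valued measure whose total variation is at most $\Delta u$. By Proposition~\ref{prop:mass}, it gives no mass to $\Sigma\cap B_2$. By Lemma~\ref{lem:crude}, it is absolutely continuous on $B_2\setminus\Sigma$. Hence $u\in W^{2,1}(B_2)$.

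Set $H=\|D^2u\|$ and $N=2(n+5)/\e$. At points where $H\le\bar e^{-N}$, we have $\log(2+H)\le(N+2)\psi$. At points where $H>\bar e^{-N}\ge1$, we have
\[
 H\log^2(2+H)\le CH^{1+\e/2}\le CH^{1+\e}\bar e^{\,N\e/2}=C\bar e^{\,n+5}H^{1+\e}.
\]
Therefore
\[
 \int_{B_1}H\log^2(2+H)\,dx\le C\int_{B_1}\psi^2\Delta u\,dx+C\int_{B_1\setminus\Sigma}\bar e^{\,n+5}H^{1+\e}\,dx.
\]
Proposition~\ref{prop:mass} and Lemma~\ref{lem:crude} bound the right-hand side.
\end{proof}

\subsection{The size of the singular set}
We convert the perimeter bound in \eqref{eq:mass} into a covering by the argument behind Gustin's boxing inequality \cite{G}.

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
We may assume \eqref{eq:norm}. For $x\in B_1$, \eqref{eq:edist} and the bound $e\le16L$ give $e(x)\le C\dist(x,\Sigma)$. The integral estimate now follows from \eqref{eq:mass}.

It remains to show that $\mathcal H^{n-1,2}(\Sigma\cap B_1)=0$. Let $U_\tau=B_2\cap\{\psi>\tau\}$. Since $\int_1^\infty d\tau/\tau=\infty$, the estimate \eqref{eq:mass} provides a sequence $\tau\to\infty$ along which
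\begin{equation}\label{eq:tau}
 \tau^2P(U_\tau;B_2)\to0.
\end{equation}
Fix a large $\tau$ in this sequence, and let $x\in\Sigma\cap B_1$. By \eqref{eq:edist}, the ball $B_{\exp(-\tau)}(x)$ is contained in $U_\tau$. On the other hand, the bound on $\int1/e$ gives $|U_\tau|\le C\exp(-\tau)$. By continuity, there is a radius $r_x$ such that
\[
 \exp(-\tau)\le r_x\le C\exp(-\tau/n)<1,\qquad|U_\tau\cap B_{r_x}(x)|=\tfrac12|B_{r_x}(x)|.
\]
The relative isoperimetric inequality \cite[Chapter 5]{EG} yields $r_x^{n-1}\le CP(U_\tau;B_{r_x}(x))$.

By Vitali's lemma, there are disjoint balls $B_{r_i}(x_i)$ in this family whose fivefold dilates cover $\Sigma\cap B_1$. The dilates have diameters $10r_i\le C\exp(-\tau/n)$, and $|\log(10r_i)|\le\tau$ when $\tau$ is large. Hence
\[
 \sum_i(10r_i)^{n-1}|\log(10r_i)|^2\le C\tau^2\sum_iP(U_\tau;B_{r_i}(x_i))\le C\tau^2P(U_\tau;B_2).
\]
By \eqref{eq:tau}, the right-hand side tends to zero. Finally, countably many rescaled balls cover the original domain, so $\mathcal H^{n-1,2}(\Sigma)=0$.
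\end{proof}

\section{Sharpness in dimensions at least three}\label{sec:sharp}

In this section we prove Theorem~\ref{thm:sharp}. The examples depend on a function $\gamma$, which plays the role of the slope increments $\gamma_j$ in Section~\ref{sec:prelim}, and on a compact set $F\subset\R$.

We call $\gamma:(0,\infty)\to(0,1]$ \emph{admissible} if
\begin{equation}\label{eq:adm}
 \gamma\text{ is nondecreasing},\qquad t^{-1/8}\gamma(t)\text{ is nonincreasing},\qquad K:=\int_0^1\frac{\gamma(t)}t\,dt<\infty.
\end{equation}
Such a function is locally Lipschitz on $(0,\infty)$ and tends to $0$ as $t\to0$. We associate with it
\[
 \mu(r)=\gamma(r^2)^{-2}\quad(r>0),\qquad\mu(0)=\infty.
\]
Then $\mu$ is nonincreasing and $r^{1/2}\mu(r)$ is nondecreasing on $(0,\infty)$. In particular,
\begin{equation}\label{eq:mu}
 \int_0^r\mu(s)\,ds\le2r\mu(r).
\end{equation}

\subsection{A subsolution that is singular along a line}
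Let $f,W,g$ be the even convex $C^1$ functions on $\R$ that vanish at $0$ and satisfy, for $t>0$,
\[
 f'(t)=\gamma(t),\qquad W''(t)=\frac{\gamma(t)}t,\qquad g''(t)=\mu(t).
\]
Their first derivatives are locally absolutely continuous on $\R$.

\begin{lem}\label{lem:sub}
Let $\gamma$ be admissible. The function
\[
 \Theta(x)=34\big(W(x_1)+g(x_2)\big)+x_3^2\big(f(x_1)+g(x_2)\big)
\]
is convex in $\R^2\times(-1,1)$ and satisfies $\det D^2\Theta\ge1$ there in the sense of Aleksandrov. Moreover,
\begin{equation}\label{eq:Theta}
 0\le\Theta(x)\le(34K+1)|x_1|+35g(x_2)\qquad\text{if }|x_1|,|x_3|\le1.
\end{equation}
\end{lem}

\begin{proof}
Let $t=|x_1|>0$ and $r=|x_2|>0$. The functions $\gamma(t)/t$ and $\mu(r)$ are nonincreasing, so
\[
 f(t)\ge\tfrac12t\gamma(t),\qquad g(r)\ge\tfrac12r^2\mu(r).
\]
Together with \eqref{eq:mu}, these bounds give
\[
 (f')^2\le2fW'',\qquad(g')^2\le8gg''.
\]
For $\xi\in\R^3$ and almost every $x$,
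\[
 D^2\Theta\,\xi\cdot\xi=(34W''+x_3^2f'')\xi_1^2+(34+x_3^2)g''\xi_2^2+4x_3(f'\xi_1+g'\xi_2)\xi_3+2(f+g)\xi_3^2.
\]
The mixed terms satisfy
\[
 4|f'\xi_1\xi_3|\le f\xi_3^2+8W''\xi_1^2,\qquad4|g'\xi_2\xi_3|\le g\xi_3^2+32g''\xi_2^2.
\]
Since $f''\ge0$ and $|x_3|<1$, we conclude that
\[
 D^2\Theta\ge\operatorname{diag}(2W'',\,2g'',\,f+g)\qquad\text{a.e.}
\]
As $\Theta\in W^{2,1}_{\rm loc}$, it is convex.

We now estimate the determinant. If $t\ge r^2$, then
\[
 \det D^2\Theta\ge4W''g''f\ge2\gamma(t)^2\mu(r)\ge2.
\]
If $t<r^2$, then $W''(t)\ge\gamma(r^2)/r^2$, and so
\[
 \det D^2\Theta\ge4W''g''g\ge2\gamma(r^2)\mu(r)^2=2\gamma(r^2)^{-3}\ge2.
\]
The Monge--Amp\`ere measure dominates its absolutely continuous part, so the inequality holds in the sense of Aleksandrov. Finally, \eqref{eq:Theta} follows from $W(t)\le Kt$ and $f(t)\le t$ for $0\le t\le1$.
\end{proof}

\subsection{Solutions with prescribed singular lines}

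\begin{prop}\label{prop:ex}
Let $n\ge3$ and let $\gamma$ be admissible. Let $F\subset[0,1/4]$ be nonempty and compact, and set $d=\dist(\cdot,F)$. Suppose that
\begin{equation}\label{eq:F}
 \int_{-1}^1\mu(d(s))\,ds<\infty.
\end{equation}
Then there is a bounded convex solution of $\det D^2u=1$ in $B_1\subset\R^n$ with the following properties.
\begin{enumerate}
\item[(i)] The singular set contains $\{x\in B_1:x_1=0,\ x_2\in F\}$.
\item[(ii)] For all sufficiently small $r>0$,
\[
 \int_{B_{1/2}\cap\{\|D^2u\|>r^{-1/2}\}}\|D^2u\|\,dx\ge c(n)\,\big|\{s\in\R:d(s)\le r\}\big|.
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the Dirichlet problem.} By \eqref{eq:F}, there is a convex function $V\in C^1([-1,1])$, with absolutely continuous derivative, such that $V''=35\mu(d)$ almost everywhere. For $p\in F$, let $\ell_p$ be the tangent line of $V$ at $p$. Since $\mu(d(s))\ge\mu(|s-p|)$, two integrations give
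\begin{equation}\label{eq:V}
 V(s)\ge\ell_p(s)+35g(s-p)\qquad\text{for }|s|\le1.
\end{equation}
Let $v$ be the Aleksandrov solution of $\det D^2v=1$ in the unit ball of $\R^3$ with boundary values
\[
 \varphi(x)=(34K+2)|x_1|+V(x_2).
\]
The function $\varphi$ is constant on each chord parallel to the $x_3$-axis, so $v\le\varphi$ by convexity. For $p\in F$, the function
\[
 \ell_p(x_2)+|x_1|+\Theta(x_1,x_2-p,x_3)
\]
is a subsolution by Lemma~\ref{lem:sub}. It lies below $\varphi$ by \eqref{eq:Theta} and \eqref{eq:V}. The comparison principle therefore gives
\begin{equation}\label{eq:sandwich}
 \ell_p(x_2)+|x_1|\le v(x)\le V(x_2)+(34K+2)|x_1|\qquad\text{for all }p\in F.
\end{equation}
Define
\[
 u(x)=v(x_1,x_2,x_3)+\frac12\sum_{i=4}^nx_i^2.
\]
Then $u$ is bounded and convex, and $\det D^2u=1$ in $B_1\subset\R^n$. By \eqref{eq:sandwich}, $v(0,p,x_3)=V(p)$ for $p\in F$. Thus each point of the set in (i) is an interior point of a segment on which $u$ is constant. Every supporting plane at such a point contains the graph over that segment, which proves (i).

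\medskip\noindent
\emph{Step 2: concentration of the Hessian.} Let $\kappa=\max|V'|$ and $t=4\kappa r$. Write $\hat x=(x_3,\dots,x_n)$. For small $r$, the set
\[
 R=\{x:|x_1|<t,\ d(x_2)\le r,\ |\hat x|<1/4\}
\]
is contained in $B_{1/2}$. Let $a$ be the $(n-1)$-dimensional measure of $R\cap\{x_1=0\}$. Then $a$ is a dimensional multiple of $|\{d\le r\}|$, and $|R|=8\kappa ra$.

If $|x_2-p|\le r$ with $p\in F$, then $V(x_2)-\ell_p(x_2)\le2\kappa r$. By \eqref{eq:sandwich},
\[
 u(t,x_2,\hat x)+u(-t,x_2,\hat x)-2u(0,x_2,\hat x)\ge2t-4\kappa r=t.
\]
By Theorem~\ref{thm:main}, $u\in W^{2,1}_{\rm loc}$. Hence, for almost every $(x_2,\hat x)$, the left-hand side equals $\int_{-t}^t(t-|x_1|)D_{11}u\,dx_1$. This shows that $\int_{-t}^tD_{11}u\,dx_1\ge1$, and so
\[
 \int_RD_{11}u\,dx\ge a.
\]
The part of $R$ where $D_{11}u\le r^{-1/2}$ contributes at most $8\kappa r^{1/2}a$, which is less than $a/2$ for small $r$. Since $D_{11}u\le\|D^2u\|$, we obtain (ii).
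\end{proof}

\subsection{Choice of the parameters}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(i)]
For each $m\ge1$, choose $J_m\ge1$ so large that the numbers
\[
 r_m=\exp(-J_m),\qquad a_m=8^{-m}J_m^{-2}
\]
satisfy $r_m\le a_m$ and
\begin{equation}\label{eq:omega}
 \omega(t)\ge16^mJ_m^2\qquad\text{for all }t>r_m^{-1/2}.
\end{equation}
This is possible because $\log^2t>J_m^2/4$ in this range and $\omega(t)/\log^2t\to\infty$. Define
\[
 \gamma(t)=\sum_{m=1}^\infty\frac{2^{-m}}{J_m}\min\Big\{1,\Big(\frac t{r_m^2}\Big)^{1/8}\Big\}.
\]
Each term has the two monotonicity properties in \eqref{eq:adm}. Moreover, $\gamma\le1$ and
\[
 K=\sum_m2^{-m}J_m^{-1}(8+2J_m)\le10.
\]
Thus $\gamma$ is admissible. Keeping only the $m$-th term, we see that
\begin{equation}\label{eq:mum}
 \mu(s)\le4^mJ_m^2(r_m/s)^{1/2}\qquad\text{for }0<s\le r_m.
\end{equation}

Let $b_m=\sum_{k\ge m}a_k\le1/7$, and let $I_m=[b_{m+1},b_m]$. Divide $I_m$ into equal subintervals whose length lies in $[r_m,2r_m]$. Let $F$ consist of $0$ and the endpoints of all these subintervals. This set is compact, and $d\le r_m$ on $I_m$. By \eqref{eq:mum}, the integral of $\mu(d)$ over one subinterval of $I_m$ is at most $4\cdot4^mJ_m^2r_m$. Hence
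\[
 \int_{I_m}\mu(d)\,ds\le4\cdot4^mJ_m^2a_m=4\cdot2^{-m}.
\]
The integral over $[-1,1]\setminus[0,b_1]$ is finite by \eqref{eq:mu}. Therefore \eqref{eq:F} holds.

Let $u$ be the solution given by Proposition~\ref{prop:ex}. For large $m$, apply part (ii) of that proposition with $r=r_m$. With \eqref{eq:omega}, it gives
\[
 \int_{B_{1/2}}\|D^2u\|\,\omega\big(\|D^2u\|\big)\,dx\ge c(n)\,a_m\,16^mJ_m^2=c(n)2^m.
\]
Letting $m\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(ii)]
Choose $\delta\in(0,1)$ with $2+3\delta<\eta$. The function
\[
 \gamma(t)=\big(16+\log^+(1/t)\big)^{-1-\delta}
\]
is admissible, since $0\le t\gamma'/\gamma\le(1+\delta)/16\le1/8$. For this choice, $\mu(r)=(16+2\log^+(1/r))^{2+2\delta}$.

Let $F\subset[0,1/4]$ be the symmetric Cantor set whose $j$-th generation, $j\ge0$, consists of $2^j$ intervals of length
\[
 l_j=2^{-j-2}(j+1)^{-2-3\delta}.
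\]
Since $2^jl_j\to0$, we have $|F|=0$. The gap removed from each interval of generation $j$ has length $l_j-2l_{j+1}$, which is comparable to $2^{-j}(j+1)^{-3-3\delta}$. Applying \eqref{eq:mu} on each gap, we find
\[
 \int_0^{1/4}\mu(d)\,ds\le C\sum_{j\ge0}(j+1)^{-3-3\delta}(j+1)^{2+2\delta}<\infty.
\]
The rest of $[-1,1]$ is handled by \eqref{eq:mu}. Thus Proposition~\ref{prop:ex} applies.

Let $\nu$ be the probability measure on $F$ that gives mass $2^{-j}$ to each interval of generation $j$. If $l_{j+1}\le r<l_j$, then an interval of length $2r$ meets at most four intervals of generation $j$. Its $\nu$-measure is therefore at most
\[
 4\cdot2^{-j}\le Cr|\log r|^{2+3\delta}.
\]
Let $\sigma$ be the product of the Dirac mass at $x_1=0$, the measure $\nu$ in $x_2$, and Lebesgue measure on $\{|\hat x|<1/4\}$. By Proposition~\ref{prop:ex}(i), $\sigma$ is a nonzero measure carried by $\Sigma\cap B_{1/2}$. For all $x$ and all small $r$, it satisfies
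\[
 \sigma(B_r(x))\le Cr^{n-1}|\log r|^{2+3\delta}.
\]
Since $\eta>2+3\delta$, the mass distribution principle gives $\mathcal H^{n-1,\eta}(\Sigma\cap B_{1/2})=\infty$.
\end{proof}

\end{document}
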